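\documentclass[10pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amssymb,amsmath,amsthm,enumerate}
\usepackage[bookmarks]{hyperref}

\newcommand{\Acal}{\mathcal{A}}
\newcommand{\Bcal}{\mathcal{B}}
\newcommand{\Ecal}{\mathcal{E}}
\newcommand{\Hcal}{\mathcal{H}}
\newcommand{\Kcal}{\mathcal{K}}
\newcommand{\Mcal}{\mathcal{M}}
\newcommand{\Pcal}{\mathcal{P}}
\newcommand{\Ucal}{\mathcal{U}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

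\title[Expanders and Kazhdan subgroups]{Groups containing expanders have\\ infinite Kazhdan subgroups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every countable group into which an expander weakly embeds has an infinite subgroup with Kazhdan's property (T), and that a subsequence of the expander concentrates near cosets of this subgroup. Thus, of the two obstructions that led to exotic crossed product functors, the one affecting reduced cross-sectional algebras never occurs without the one affecting full cross-sectional algebras. It follows that there are no expanders in direct limits of groups with the Haagerup property, in locally indicable groups, or in groups of smooth diffeomorphisms of the circle.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

At the turn of the century M.~Gromov showed that the Cayley graph of a finitely generated group can contain an expander (see \cite{Gr}, and also \cite{AD,Os}). From this Higson, Lafforgue and Skandalis \cite{HLS} obtained a counterexample to the Baum--Connes conjecture with coefficients. In the language of Fell bundles, the expander provides a projection which prevents the reduced cross-sectional algebra from preserving a short exact sequence, even in $K$-theory. The full cross-sectional algebra does preserve exact sequences, but it has an older obstruction of its own, namely the projection attached to an infinite subgroup with property (T). Exotic crossed product functors entered the subject as a way of passing between these two obstacles \cite{BGW,BEW}. Abadie and Ferraro \cite{AF} studied such functors on Fell bundles, and showed that those with the hereditary subbundle property send equivalent bundles to Morita--Rieffel equivalent $C^*$-algebras.

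The two obstructions look independent. For an expander of large girth the full assembly map is bijective on the coefficients defined by the expander \cite{WY,BGW}, and the limit of the graphs is a tree, which shows no trace of property (T). One could therefore hope for a group that contains an expander and has no infinite Kazhdan subgroup, for instance a direct limit of groups with the Haagerup property. The purpose of this article is to prove that no such group exists (Theorem~\ref{thm:main}):
\begin{quote}
\emph{A countable group into which an expander weakly embeds has an infinite subgroup with property \textup{(T)}.}
\end{quote}
The subgroup accounts for the expander, in the sense that, along a subsequence, almost all of each graph lies at bounded distance from one coset.

Property (T) was known for certain groups built from expanders. Gromov \cite{Gr} and Silberman \cite{Si} proved it for the group presented by a \emph{random} labelling of an expander; see also \cite{OW}. Their argument uses that the random walk on a randomly labelled graph imitates the random walk on the group. An arbitrary embedding has no such feature, and the ambient group need not have property (T). We assume nothing about the group, the labelling or the girth. We know of no earlier result producing a Kazhdan subgroup from the mere presence of an expander. The hypothesis cannot be relaxed to non-exactness, or to the absence of a coarse embedding into Hilbert space (Remark~\ref{rem:sharp}).

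Several ideas in the proof have antecedents. Concentration of expanders in Hilbert space is Gromov's observation. Almost invariant vectors concentrated near the diagonal were used for compact actions by Ioana \cite{Io} and by Ozawa and Popa \cite{OP}. The passage from a measure to a locally compact group, and then to a Lie group, recalls the work of Hrushovski \cite{Hr} and of Breuillard, Green and Tao \cite{BGT} on approximate groups. The locally compact groups we obtain play a role similar to that of the factors in Shalom's superrigidity theorem \cite{Sh} and of Cornulier's resolutions \cite{Co}.

\medskip
The article is arranged as follows.

In Section~\ref{sec:parallel} we list the results to be quoted and discuss two examples. Then we pass to the ultraproduct of the graphs, where the embedding becomes a labelling of the edges by group elements. We call a map into a $G$-space \emph{parallel} if it is equivariant along the edges. The spectral gap says that an almost parallel map into a unitary representation is close to a parallel one, and a parallel map into $G/V$ says that the expander concentrates near cosets of $V$.

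Section~\ref{sec:lc} contains the main step. We show that the symmetries of the parallel maps into a given representation include a large locally compact group (Theorem~\ref{thm:lc}). By the solution of Hilbert's fifth problem, this yields a subgroup which carries the expander and under which all those parallel maps are almost periodic.

The main theorem is deduced in Section~\ref{sec:main} by a diagonal argument, and there we also list classes of groups that contain no expanders. In the last section we return to Fell bundles. We show that the projections of \cite{HLS} cannot arise over a group without infinite Kazhdan subgroups, and that for a torsion-free group containing an expander the full assembly map with coefficients is not surjective.

\section{Expanders and parallel maps}\label{sec:parallel}

\subsection{Notation and quoted results}\label{sub:notation}

The letter $G$ stands for a countable discrete group. Unitary representations act on separable Hilbert spaces, and we write $gv$ for the action of $g\in G$ on a vector $v$. The norm of a measure is its total variation, and $g\rho$ is the image of the measure $\rho$ under a map $g$.

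A \emph{weighted graph} is a finite set $X$ with a symmetric probability measure $w$ on $X\times X$ whose marginal $m$ has full support. It has \emph{spectral gap} $\kappa\in(0,1]$ if every Hilbert space valued function $F$ on $X$, with mean $\overline F=\int F\,dm$, satisfies
\begin{equation}\label{eq:gap}
\kappa\int\|F(x)-\overline F\|^2\,dm(x)\leq\frac12\int\|F(x)-F(y)\|^2\,dw(x,y).
\end{equation}
Equivalently, the Markov operator with matrix $w(x,y)/m(x)$ fixes only the constants and has spectrum in $[-1,1-\kappa]\cup\{1\}$.

\begin{definition}\label{def:expander}
An \emph{expander in $G$} is a sequence of weighted graphs $(X_n,w_n)$ with a common spectral gap, together with maps $f_n\colon X_n\to G$ such that:
\begin{enumerate}[(1)]
\item for some finite $S\subset G$, we have $f_n(x)^{-1}f_n(y)\in S$ whenever $w_n(x,y)>0$;
\item $\max_{g\in G}m_n(f_n^{-1}(g))\to0$.
\end{enumerate}
If one exists, we say that $G$ \emph{contains an expander}.
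\end{definition}

For graphs of bounded degree with their usual weights this is Gromov's notion of weak embedding, which includes coarse embeddings.

A \emph{coarse embedding} of a countable group $Q$ into a Hilbert space is a map $h$ such that $\sup_q\|h(q)-h(qs)\|<\infty$ for each $s\in Q$, and $\|h(q)-h(q')\|\to\infty$ as $q^{-1}q'$ leaves the finite sets. The proof of the main theorem uses the following five results.

\begin{enumerate}[(F1)]
\item (Loeb \cite{Lo}.) Let $(X_n,m_n)$ be finite probability spaces and $\omega$ a free ultrafilter on $\N$. On the ultraproduct $\prod_\omega X_n$, the formula $m(\prod_\omega A_n)=\lim_\omega m_n(A_n)$ extends to a complete probability measure for which every measurable set differs from a set $\prod_\omega A_n$ by a null set.
\item (Mackey, after Weil \cite[Theorem~7.1]{Ma}.) A standard Borel group with a non-zero finite measure that is quasi-invariant under left translations has a second countable locally compact group topology generating its Borel structure.
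\item (Gleason, Yamabe; see \cite{MZ}.) Every locally compact group has an open subgroup $L_1$ with a compact normal subgroup $K$ such that $L_1/K$ is a connected Lie group.
\item (Guentner, Higson and Weinberger \cite{GHW}.) Every countable subgroup of a connected Lie group coarsely embeds into Hilbert space.
\item (Bekka and Valette \cite{BV}.) A countable group without property (T) has a unitary representation with almost invariant vectors and no non-zero finite dimensional subrepresentation.
\end{enumerate}

We also use some standard facts of measure theory (see \cite{Ke}). The finite measures on a standard Borel space form a standard Borel space, on which absolute continuity is a Borel relation. A Borel family of measures dominated by one measure has jointly Borel densities. A Borel homomorphism between Polish groups is continuous.

\subsection{Two guiding examples}

\subsubsection{The Fell bundle of an expander}\label{ex:bundle}
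Suppose that $Y\subset G$ is a disjoint union of finite subgraphs $X_n$ of a Cayley graph, and that the $X_n$ form an expander. Translation restricts to a partial action of $G$ on $\ell^\infty(Y)$, with Fell bundle $\Bcal$. The Laplacian of $\bigsqcup X_n$ is a finitely supported section of $\Bcal$ with a spectral gap, so the projection $p$ onto its kernel belongs to $C^*_r(\Bcal)$. The matrix entries of $p$ on $X_n$ equal $1/|X_n|$. Hence its Fourier coefficients lie in the ideal of $\Bcal$ defined by $c_0(Y)$. But $p$ has infinite rank, so it is not in the cross-sectional algebra of that ideal, which consists of compact operators. This is the failure of exactness exploited in \cite{HLS}.

\subsubsection{Passing to subgroups}
If $G$ contains an expander, so does $G*\Z$. Thus property (T) can only be expected of a subgroup. Given a homomorphism $\chi\colon G\to\Z$, inequality \eqref{eq:gap} for $\chi\circ f_n$ shows that most of $f_n(X_n)$ is near one coset of $\ker\chi$. This suggests replacing $G$ by a smaller group whenever property (T) fails. There are two difficulties. For a general isometric action on a Hilbert space, the elements that move a point by a small amount do not form a subgroup. Besides, the process might never end. Section~\ref{sec:lc} deals with the first difficulty and Section~\ref{sec:main} with the second.

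\subsection{Parallel maps}

Fix weighted graphs $(X_n,w_n)$ with spectral gap $\kappa$, and a free ultrafilter $\omega$. Let $(\Omega,m)$ and $(\Omega\times\Omega,w)$ be the spaces given by (F1) for $(X_n,m_n)$ and $(X_n\times X_n,w_n)$. Both coordinate projections send $w$ to $m$. A point $x\in\Omega$ is represented by a sequence $(x_n)$. Statements about points $x$ are meant $m$-almost everywhere, and statements about pairs $(x,y)$ are meant $w$-almost everywhere.

If $Z$ is a complete separable metric space and $z_n\colon X_n\to Z$, then $\lim_\omega z_n(x_n)$ is defined on a measurable set and is measurable there. Indeed, if $(q_j)$ is dense in $Z$, the limit exists exactly when $\inf_j\lim_\omega d(z_n(x_n),q_j)=0$.

\begin{definition}
A sequence $f=(f_n)$ of maps $f_n\colon X_n\to G$ is \emph{tight} if
\[
c(x,y):=\lim_\omega f_n(x_n)^{-1}f_n(y_n)
\]
exists in the discrete space $G$ almost everywhere. In that case, a measurable map $z$ from $\Omega$ to a standard Borel $G$-space is \emph{parallel} (for $f$) if $z(x)=c(x,y)z(y)$ almost everywhere. Maps that agree almost everywhere are identified.
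\end{definition}

Condition (1) of Definition~\ref{def:expander} implies tightness. Until the end of Section~\ref{sec:lc}, $f$ is an arbitrary tight sequence. For a unitary representation $\Hcal$ of $G$ and $\xi\in L^2(\Omega,\Hcal)$, put
\[
\Ecal(\xi):=\frac12\int\|\xi(x)-c(x,y)\xi(y)\|^2\,dw(x,y).
\]

\begin{lemma}\label{lem:poincare}
For every $\xi\in L^2(\Omega,\Hcal)$ there is a parallel map $\zeta\in L^2(\Omega,\Hcal)$ such that $\kappa\|\xi-\zeta\|^2\leq\Ecal(\xi)$. It can be taken of the form
\begin{equation}\label{eq:form}
\zeta(x)=\lim_\omega f_n(x_n)^{-1}v_n,\qquad v_n\in\Hcal,
\end{equation}
the limit being in norm.
\end{lemma}

\begin{proof}
Let $\Ucal$ be the Hilbert space ultraproduct of the spaces $L^2(X_n,m_n;\Hcal)$. A sequence $(\xi_n)$ with values in one finite subset of $\Hcal$ defines an element of $\Ucal$ and a simple function on $\Omega$, with the same norm. By (F1) these simple functions are dense, so we may regard $L^2(\Omega,\Hcal)$ as a closed subspace of $\Ucal$. It contains every sequence with values in one compact set.

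If a sequence $(\zeta_n)$ represents an element $\zeta$ of this subspace, then $\lim_\omega\zeta_n(x_n)=\zeta(x)$. In fact, for $(\xi_n)$ as above with limit $\xi$, truncation gives
\[
\int\lim_\omega\|\zeta_n(x_n)-\xi(x)\|^2\,dm\leq\|\zeta-\xi\|^2.
\]
So $\int\lim_\omega\|\zeta_n(x_n)-\zeta(x)\|^2\,dm\leq4\|\zeta-\xi\|^2$, which can be made arbitrarily small.

Define
\[
(M_n\xi_n)(x):=\sum_{y\in X_n}\frac{w_n(x,y)}{m_n(x)}\,f_n(x)^{-1}f_n(y)\,\xi_n(y).
\]
Pointwise multiplication by $f_n$ conjugates $M_n$ to the Markov operator of $X_n$. Thus $M_n$ is self-adjoint with spectrum in $[-1,1-\kappa]\cup\{1\}$, and its fixed vectors are the functions $x\mapsto f_n(x)^{-1}v$. Let $M$ be the ultraproduct of the $M_n$.

We claim that $M$ preserves $L^2(\Omega,\Hcal)$. Let $(\xi_n)$ take values in a finite subset $A$ of the unit ball, and choose a finite $S\subset G$ with $w(c\notin S)<\varepsilon$. Delete from $M_n\xi_n$ the terms with $f_n(x)^{-1}f_n(y)\notin S$. By Jensen's inequality this changes $M\xi$ by at most $\sqrt\varepsilon$. The resulting sequence takes values in the convex hull of $SA\cup\{0\}$, which is compact. This proves the claim. For such sequences we also have $\la(1-M)\xi,\xi\ra=\Ecal(\xi)$, and by continuity this holds on all of $L^2(\Omega,\Hcal)$.

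The spectral projection $P$ of $M$ at $1$ is a continuous function of $M$. Hence it preserves $L^2(\Omega,\Hcal)$, and it is the ultraproduct of the corresponding projections of the $M_n$. Then $\zeta:=P\xi$ is parallel and has the form \eqref{eq:form}. The estimate follows from $\kappa(1-P)\leq1-M$.
\end{proof}

\begin{lemma}\label{lem:tools}
The following statements hold.
\begin{enumerate}[(1)]
\item A measurable map $z$ from $\Omega$ to a standard Borel space such that $z(x)=z(y)$ is constant. In particular, a measurable set $A$ with $1_A(x)=1_A(y)$ is null or conull.
\item Every parallel map into a unitary representation has constant norm and is of the form \eqref{eq:form}.
\item Every parallel map $z\colon\Omega\to G/V$ is of the form $z(x)=\lim_\omega f_n(x_n)^{-1}g_nV$, with $g_n\in G$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1), apply Lemma~\ref{lem:poincare} to the trivial representation and to the functions $1_B\circ z$, with $B$ Borel. In (2) the norm is constant by (1), so Lemma~\ref{lem:poincare} applies with $\Ecal=0$. For (3), apply (2) to $x\mapsto\delta_{z(x)}\in\ell^2(G/V)$, and let $g_nV$ be a point where $|v_n|$ attains its maximum.
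\end{proof}

\begin{lemma}\label{lem:frame}
Let $\Hcal$ be a unitary representation of $G$, and $\Hcal_0\subset L^2(\Omega,\Hcal)$ the closed subspace of parallel maps.
\begin{enumerate}[(1)]
\item $\Hcal_0$ is separable. There is a strongly measurable family of linear isometries $a(x)\colon\Hcal_0\to\Hcal$ with $a(x)\zeta=\zeta(x)$ for each $\zeta\in\Hcal_0$, and $a(x)=c(x,y)a(y)$.
\item Let $T(x)$ be a measurable family of positive trace class operators on $\Hcal$ with $T(x)=c(x,y)T(y)c(x,y)^{-1}$. Then the range of $T(x)$ is contained in that of $a(x)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) For $\zeta,\zeta'\in\Hcal_0$ the function $\la\zeta(x),\zeta'(x)\ra$ is constant, by Lemma~\ref{lem:tools}. Let $(\zeta_j)$ be an orthonormal basis of $\Hcal_0$. Every finite subfamily is pointwise orthonormal, so $\sum_j\int|\la\zeta_j(x),v\ra|^2\,dm\leq\|v\|^2$ for $v\in\Hcal$. Letting $v$ run through a basis of $\Hcal$, we see that there are only countably many $j$. Now define $a(x)\zeta_j:=\zeta_j(x)$.

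(2) Apply Lemma~\ref{lem:tools}(2) to the representation of $G$ on the Hilbert--Schmidt operators. We get $T(x)=\lim_\omega f_n(x_n)^{-1}T_nf_n(x_n)$ in operator norm, with $T_n$ compact. Replacing $T_n$ by $|T_n|$ we may assume $T_n\geq0$. Let $t_n^1\geq t_n^2\geq\cdots$ be the eigenvalues of $T_n$, listed with multiplicity, and $v_n^i$ corresponding orthonormal eigenvectors. By the minimax principle, the $i$-th eigenvalue of $T(x)$ is $t^i:=\lim_\omega t_n^i$.

Suppose $t^i>0$, and put $u_n:=f_n(x_n)^{-1}v_n^i$. Then $\lim_\omega\|T(x)u_n-t^iu_n\|=0$. As $T(x)$ is compact, $T(x)u_n$ converges in norm along $\omega$, and therefore so does $u_n$. Its limit $\zeta^i(x)$ defines a parallel map, so it lies in the range of $a(x)$. The vectors $\zeta^i(x)$ are orthonormal eigenvectors of $T(x)$ accounting for all its non-zero eigenvalues. Hence their closed span contains the range of $T(x)$.
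\end{proof}

\subsection{Reduction to subgroups}\label{sub:reduction}

Let $z\colon\Omega\to G/V$ be parallel, and take $g_n$ as in Lemma~\ref{lem:tools}(3). Choose a right inverse $\tau$ of the map $G\to G/V$, and set
\[
\gamma:=\tau\circ z,\qquad f_n'(x):=g_n^{-1}f_n(x)\,\tau\big(f_n(x)^{-1}g_nV\big)\in V.
\]
Then $f'$ is a tight sequence in the group $V$, with
\[
c'(x,y)=\gamma(x)^{-1}c(x,y)\gamma(y).
\]
We call $f'$ the \emph{reduction} of $f$ by $z$. If a map $\zeta'$ into a $G$-space is parallel for $f'$, then $x\mapsto\gamma(x)\zeta'(x)$ is parallel for $f$.

Given $V'\subset V$, a \emph{lift} of $z$ to $G/V'$ is a parallel map $\Omega\to G/V'$ whose composition with $G/V'\to G/V$ is $z$. By the last remark, every map into $V/V'$ that is parallel for $f'$ provides a lift.

\begin{lemma}\label{lem:lift}
Let $z\colon\Omega\to G/V$ be parallel.
\begin{enumerate}[(1)]
\item There is a finitely generated subgroup $V'\subset V$ such that $z$ lifts to $G/V'$.
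\item If $V'$ is normal in $V$ and $V/V'$ coarsely embeds into Hilbert space, then $z$ lifts to $G/V'$.
\end{enumerate}
\end{lemma}

\begin{proof}
Passing to the reduction by $z$, we may assume $V=G$. Choose a finite $S\subset G$ with $w(c\notin S)<\kappa/100$.

(1) Let $V'$ be generated by $S$, and let $\xi$ be the constant map with value $\delta_{V'}\in\ell^2(G/V')$. Then $\Ecal(\xi)<\kappa/100$, so there is a parallel $\zeta$ with $\|\xi-\zeta\|<0.1$. Its constant norm is less than $1.1$. On a set of positive measure $\zeta(x)$ has a coordinate of modulus greater than $0.9$. By Lemma~\ref{lem:tools}(1) this happens almost everywhere. The coordinate is unique, because $2(0.9)^2>(1.1)^2$, and its position is a parallel map into $G/V'$.

(2) Let $h$ be a coarse embedding of $Q:=G/V'$, and write $\bar f_n$ for the image of $f_n$ in $Q$. For $t>0$ there is a map $F$ from $Q$ to the unit sphere of a Hilbert space with $\la F(q),F(q')\ra=e^{-t\|h(q)-h(q')\|^2}$. Take $t$ so small that $\la F(q),F(qs)\ra\geq1-\kappa/4$ for all $q\in Q$ and $s\in S$. For $\omega$-almost all $n$, the right side of \eqref{eq:gap} for $F\circ\bar f_n$ is at most $\kappa/2$, and so
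\[
\iint\la F(\bar f_n(x)),F(\bar f_n(y))\ra\,dm_n(x)\,dm_n(y)\geq\frac12 .
\]
There is a finite $D\subset Q$ such that $\la F(q),F(q')\ra\leq1/4$ if $q^{-1}q'\notin D$. It follows that for some $q_n\in Q$ we have $m_n\{x\colon\bar f_n(x)^{-1}q_n\in D\}\geq1/4$. Thus $\lim_\omega\bar f_n(x_n)^{-1}q_n$ exists on a set of positive measure. By Lemma~\ref{lem:tools}(1) it exists almost everywhere, and it is parallel.
\end{proof}

\section{Locally compact groups associated to parallel maps}\label{sec:lc}

\subsection{Resampling kernels}

We need a way of replacing a point by a nearby random point, distributed according to a given measure. The procedure must commute with isometries and obey a differentiation theorem. Since Lebesgue's differentiation theorem can fail for balls in infinite dimension, we use random half-spaces instead.

\begin{lemma}\label{lem:kernel}
Let $\Sigma$ be the unit sphere of a separable real Hilbert space. To each probability measure $\nu$ on $\Sigma$ and each $N\in\N$ one can associate probability measures $K_N^\nu(a)$, defined for $\nu$-almost every $a\in\Sigma$, such that:
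\begin{enumerate}[(1)]
\item $K_N^\nu(a)=k(a,\cdot)\,\nu$ for a symmetric Borel function $k$;
\item $K_N^{g\nu}(ga)=gK_N^\nu(a)$ for every orthogonal operator $g$ and $\nu$-almost every $a$;
\item if $\eta$ is a probability measure and $\nu\ll\eta$, then $\int\|K_N^\nu(a)-K_N^\eta(a)\|\,d\nu(a)\to0$ as $N\to\infty$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $(e_l)$ be an orthonormal basis and $(\beta_l)$ independent standard Gaussian variables. Put $W(a):=\sum_l\beta_l\la a,e_l\ra$ where the series converges, and $W(a):=0$ elsewhere. This is jointly measurable, and for each $a$ the series converges almost surely. Let $W_1,W_2,\ldots$ be independent copies of $W$. Let $\Pcal_N$ be the random finite partition of $\Sigma$ generated by the sets $\{W_i>0\}$ with $i\leq N$, and $\Pcal_N(a)$ the cell containing $a$. Writing $\nu_A:=\nu|_A/\nu(A)$, define
\[
K_N^\nu(a):=\E\big[\nu_{\Pcal_N(a)}\big].
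\]

Then (1) holds with $k(a,b)=\E\sum_A1_A(a)1_A(b)/\nu(A)$, the sum being over the cells of positive measure. For (2), note that the variables $\beta_l':=W(ge_l)$ are again independent standard Gaussians. The field $W'$ they define satisfies $W'(a)=W(ga)$ almost surely, for each $a$. By Fubini's theorem, $g^{-1}\Pcal_N$ agrees modulo $\nu$-null sets with a random partition having the law of $\Pcal_N$, and (2) follows.

For (3), let $p=d\nu/d\eta$. The integral is at most
\begin{equation}\label{eq:martingale}
\E\sum_{A\in\Pcal_N}\nu(A)\,\|\nu_A-\eta_A\|=\E\,\big\|p-\E_\eta[p\mid\Pcal_N]\big\|_{L^1(\eta)}.
\end{equation}
The probability that $\{W>0\}$ separates two points of $\Sigma$ is their angle divided by $\pi$. Let $(q_j)$ be dense in $\Sigma$. By the law of large numbers and Fubini's theorem, almost surely each function $a\mapsto\angle(a,q_j)$ is an $\eta$-almost everywhere limit of $\Pcal_N$-measurable functions. These functions generate the Borel sets of $\Sigma$. So \eqref{eq:martingale} tends to $0$, by martingale convergence and dominated convergence.
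\end{proof}

\subsection{Construction of the group}

Fix a unitary representation $\Hcal$ of $G$ with $\Hcal_0\neq0$, and an orthonormal basis $(\zeta_j)$ of $\Hcal_0$. Let $Z$ be the space of linear isometries $\Hcal_0\to\Hcal$, and $I$ the semigroup of linear isometries $\Hcal_0\to\Hcal_0$. Both are Polish in the strong topology. The group $G$ acts on $Z$ on the left and $I$ acts on the right. The actions commute, and for each $a\in Z$ the map $u\mapsto au$ is injective. For a measure $\theta$ on $I$, we write $a\theta$ for its image under this map.

Lemma~\ref{lem:frame} gives a parallel map $\Omega\to Z$, $x\mapsto a(x)$. Let $\nu$ be its distribution, and let $\eta$ be a convex combination, with positive coefficients, of all the measures $g\nu$, $g\in G$. Then $\eta$ is quasi-invariant under $G$. Let $\Kcal:=L^2(Z,\eta)$, with the Koopman representation. For a finite measure $\rho\ll\eta$ put $\sqrt\rho:=(d\rho/d\eta)^{1/2}\in\Kcal$. Then
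\begin{equation}\label{eq:hellinger}
g\sqrt\rho=\sqrt{g\rho}\qquad\text{and}\qquad\big\|\sqrt\rho-\sqrt{\rho'}\big\|^2\leq\|\rho-\rho'\|.
\end{equation}

Choose $\alpha_j>0$ with $\sum\alpha_j^2=1$. The map $a\mapsto(\alpha_ja\zeta_j)_j$ identifies $Z$ equivariantly with a closed subset of the unit sphere of $\bigoplus_j\Hcal$. So Lemma~\ref{lem:kernel} applies to measures on $Z$.

Finally, let $\Mcal$ be the set of finite positive measures $\theta$ on $I$ such that $a\theta\ll\eta$ for $\nu$-almost every $a\in Z$.

\begin{lemma}\label{lem:theta}
For every $\varepsilon>0$ there are $N\in\N$ and $\theta\in\Mcal$ such that
\[
\int\|K_N^\nu(a)-a\theta\|\,d\nu(a)<\varepsilon .
\]
\end{lemma}

\begin{proof}
Define $\xi_N\in L^2(\Omega,\Kcal)$ by $\xi_N(x):=\sqrt{K_N^\nu(a(x))}$. We first show that $\Ecal(\xi_N)\to0$.

Fix $s\in G$. On the set $\{c=s\}$ we have $a(x)=sa(y)$, so $sK_N^\nu(a(y))=K_N^{s\nu}(a(x))$. Moreover, the image of $w|_{\{c=s\}}$ under $(x,y)\mapsto a(x)$ is at most $\nu$, and also at most $s\nu$. By \eqref{eq:hellinger} and the triangle inequality,
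\[
\int_{\{c=s\}}\|\xi_N(x)-s\xi_N(y)\|^2\,dw
\leq\int\|K_N^\nu-K_N^\eta\|\,d\nu+\int\|K_N^{s\nu}-K_N^\eta\|\,d(s\nu).
\]
The right side tends to $0$ by Lemma~\ref{lem:kernel}(3), and the left side is at most $2w(c=s)$. Summing over $s$, dominated convergence gives $\Ecal(\xi_N)\to0$.

By Lemma~\ref{lem:poincare}, for large $N$ there is a parallel map $\zeta\colon\Omega\to\Kcal$ as close to $\xi_N$ as we wish. Put $\rho_x:=|\zeta(x)|^2\eta$. Then $\rho_x=c(x,y)\rho_y$, and we can arrange that
\[
\int\|K_N^\nu(a(x))-\rho_x\|\,dm(x)\leq\|\xi_N-\zeta\|\,(1+\|\zeta\|)<\varepsilon .
\]

It remains to see that $\rho_x=a(x)\theta$ for a single measure $\theta$. Define positive trace class operators on $\Hcal$ by
\[
T_j(x)v:=\int_Z\la v,b\zeta_j\ra\,b\zeta_j\,d\rho_x(b).
\]
They satisfy the hypothesis of Lemma~\ref{lem:frame}(2). Hence
\[
\int_Z\|(1-a(x)a(x)^*)b\zeta_j\|^2\,d\rho_x(b)=0\qquad\text{for all }j,
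\]
that is, $\rho_x$ is concentrated on $a(x)I$. Let $\theta_x$ be its image under $b\mapsto a(x)^*b$, so that $\rho_x=a(x)\theta_x$. Since $a(x)=c(x,y)a(y)$ and $\rho_x=c(x,y)\rho_y$, we have $\theta_x=\theta_y$. By Lemma~\ref{lem:tools}(1), $\theta_x$ is a constant $\theta$. It belongs to $\Mcal$ because $\rho_x\ll\eta$.
\end{proof}

\begin{theorem}\label{thm:lc}
There is a subgroup $L$ of the unitary group of $\Hcal_0$ such that:
\begin{enumerate}[(1)]
\item $L$ has a second countable locally compact group topology, finer than the strong topology;
\item $\nu(a_0L)>0$ for some $a_0\in Z$.
\end{enumerate}
\end{theorem}

\begin{proof}
We begin by finding a largest measure class in $\Mcal$. If $\theta,\theta'\in\Mcal$ are mutually singular, then so are $a\theta$ and $a\theta'$ for every $a$. So $a\mapsto\sqrt{a\theta}$ and $a\mapsto\sqrt{a\theta'}$ are orthogonal in the separable space $L^2(Z,\nu;\Kcal)$. Therefore a maximal family of mutually singular probability measures in $\Mcal$ is countable, and it is non-empty by Lemma~\ref{lem:theta}. Let $\Theta\in\Mcal$ be a convex combination of its members with positive coefficients. For $\theta\in\Mcal$, the part of $\theta$ singular to $\Theta$ is again in $\Mcal$, so it vanishes by maximality. Thus
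\begin{equation}\label{eq:maximal}
\theta\ll\Theta\qquad\text{for all }\theta\in\Mcal.
\end{equation}

We claim that the Borel set $I_0:=\{u\in I\colon u\Theta\ll\Theta\}$ is $\Theta$-conull. The Borel set $Z_0:=\{b\in Z\colon b\Theta\ll\eta\}$ is $G$-invariant and $\nu$-conull, hence $\eta$-conull. If $a\in Z_0$ then $a\Theta\ll\eta$, so $au\in Z_0$ for $\Theta$-almost every $u$. By Fubini's theorem, for $\Theta$-almost every $u$ we have $a(u\Theta)\ll\eta$ for $\nu$-almost every $a$. This says that $u\Theta\in\Mcal$, and the claim follows from \eqref{eq:maximal}.

Let $L$ be the set of unitaries $u$ such that $u$ and $u^{-1}$ belong to $I_0$. It is a Borel subgroup of the unitary group of $\Hcal_0$, and $\Theta|_L$ is quasi-invariant under left translations by $L$. Consider the Borel relation
\[
R:=\{(a,b)\in Z\times Z\colon b\in aI_0\}
\]
and its transpose $R^t$. If $b=au$ and $a=bu'$ then $uu'=u'u=1$. Hence $R\cap R^t=\{(a,b)\colon b\in aL\}$.

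Take $N$ and $\theta$ as in Lemma~\ref{lem:theta} for $\varepsilon=1/4$, and define measures on $Z\times Z$ by
\[
\Pi:=\int\delta_a\otimes K_N^\nu(a)\,d\nu(a),\qquad\Pi':=\int\delta_a\otimes a\theta\,d\nu(a).
\]
Then $\|\Pi-\Pi'\|<1/4$. As $\theta\ll\Theta$, the measure $\Pi'$ is concentrated on $R$, so $\Pi(R)>3/4$. By Lemma~\ref{lem:kernel}(1), $\Pi$ is a symmetric probability measure. It follows that
\[
\Pi(R\cap R^t)>\frac12\qquad\text{and}\qquad\theta(L)=\Pi'(R\cap R^t)>\frac14 .
\]
The second inequality gives $\Theta(L)>0$. By (F2), $L$ has a second countable locally compact topology generating its Borel structure. Its inclusion in the unitary group is Borel, hence continuous. This proves (1). Since $\Pi\ll\nu\otimes\nu$, the first inequality gives $\int\nu(aL)\,d\nu(a)>0$, which proves (2).
\end{proof}

\begin{corollary}\label{cor:ap}
For every unitary representation $\Hcal$ of $G$ there are a subgroup $V$ and a parallel map $z\colon\Omega\to G/V$ with the following property. For every parallel $\zeta\colon\Omega\to\Hcal$ and almost every $x$, the orbit of $\zeta(x)$ under the stabilizer of $z(x)$ is relatively compact.
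\end{corollary}

\begin{proof}
If $\Hcal_0=0$, take $V=G$. Otherwise let $L$ and $a_0$ be as in Theorem~\ref{thm:lc}, and $K\subset L_1\subset L$ as in (F3). The index of $L_1$ in $L$ is countable, so after changing $a_0$ we may assume $\nu(a_0L_1)>0$. By Lemma~\ref{lem:tools}(1), $a(x)\in Ga_0L_1$ almost everywhere. Let $V_1\subset G$ be the stabilizer of the set $a_0L_1$. We get a parallel map $z_1\colon\Omega\to G/V_1$ by putting $z_1(x):=gV_1$ when $a(x)\in ga_0L_1$.

The formula $va_0=a_0\phi(v)$ defines a homomorphism $\phi\colon V_1\to L_1$. Put $V:=\phi^{-1}(K)$. Then $V$ is normal in $V_1$, and $V_1/V$ is a countable subgroup of the connected Lie group $L_1/K$. By (F4) and Lemma~\ref{lem:lift}(2), $z_1$ lifts to a parallel map $z\colon\Omega\to G/V$.

If $z(x)=gV$, then $a(x)=ga_0u$ for some $u\in L_1$, and the stabilizer of $z(x)$ is $gVg^{-1}$. The orbit of $\zeta(x)=a(x)\zeta$ under this group is $ga_0\phi(V)u\zeta$. It is contained in the compact set $ga_0Ku\zeta$.
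\end{proof}

\section{Existence of Kazhdan subgroups}\label{sec:main}

The subgroup in Corollary~\ref{cor:ap} depends on the representation. To overcome this we show that there are only countably many candidates, and we test them all with one representation.

\begin{proposition}\label{prop:T}
For every tight sequence in $G$ there are a subgroup $V\subset G$ with property \textup{(T)} and a parallel map $\Omega\to G/V$.
\end{proposition}

\begin{proof}
Consider the pairs $(V,z)$, where $V\subset G$ is finitely generated and $z\colon\Omega\to G/V$ is parallel. There are only countably many. Indeed, there are countably many $V$, and by Lemma~\ref{lem:tools}(1) two different parallel maps into $G/V$ differ almost everywhere. So for each coset $gV$ the sets $\{z=gV\}$ are essentially disjoint as $z$ varies, and only countably many of them have positive measure. But every $z$ takes some value with positive probability.

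List the pairs as $(V_i,z_i)$, and suppose that no $V_i$ has property (T). By (F5), $V_i$ has a unitary representation $\Hcal_i$ with almost invariant vectors and no non-zero finite dimensional subrepresentation. By the Peter--Weyl theorem, no non-zero vector of $\Hcal_i$ has relatively compact $V_i$-orbit.

Let $f^i$ be the reduction of $f$ by $z_i$, and $\gamma_i\colon\Omega\to G$ the corresponding map, as in \ref{sub:reduction}. A sufficiently invariant unit vector of $\Hcal_i$, regarded as a constant map $\xi$, has $\Ecal(\xi)<\kappa$ with respect to $f^i$. So Lemma~\ref{lem:poincare} gives a non-zero map $\zeta_i'\colon\Omega\to\Hcal_i$ that is parallel for $f^i$. Its norm is constant. Now form the separable representation
\[
\Hcal:=\bigoplus_i\operatorname{Ind}_{V_i}^G\Hcal_i ,
\]
which contains each $\Hcal_i$ as a $V_i$-invariant subspace. The maps $\zeta_i(x):=\gamma_i(x)\zeta_i'(x)$ into $\Hcal$ are parallel for $f$.

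Let $z$ be given by Corollary~\ref{cor:ap} for $\Hcal$. By Lemma~\ref{lem:lift}(1), some $z_i$ is a lift of $z$. The stabilizer of $z_i(x)$ is $\gamma_i(x)V_i\gamma_i(x)^{-1}$, and it is contained in that of $z(x)$. Hence the orbit of $\zeta_i(x)$ under it is relatively compact. This means that the non-zero vector $\zeta_i'(x)\in\Hcal_i$ has relatively compact $V_i$-orbit, a contradiction.
\end{proof}

\begin{theorem}\label{thm:main}
Let $f_n\colon X_n\to G$ be an expander in a countable group $G$. Then $G$ has an infinite subgroup $V$ with property \textup{(T)}. Moreover, $V$ can be chosen so that:
\begin{enumerate}[(1)]
\item $V$ does not coarsely embed into Hilbert space;
\item after passing to a subsequence, there are $g_n\in G$ such that for every $\varepsilon>0$ there is a finite $D\subset G$ with
\[
m_n\{x\in X_n\colon f_n(x)\in g_nVD\}\geq1-\varepsilon\qquad\text{for all }n.
\]
\end{enumerate}
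\end{theorem}

\begin{proof}
The sequence $f$ is tight. Let $V$ and $z\colon\Omega\to G/V$ be given by Proposition~\ref{prop:T}.

Suppose that $V$ coarsely embeds into Hilbert space. By Lemma~\ref{lem:lift}(2), $z$ lifts to a parallel map into $G$. By Lemma~\ref{lem:tools}(3) the lift has the form $\lim_\omega f_n(x_n)^{-1}h_n$, with $h_n\in G$. It takes some value $g$ with positive probability, so $\lim_\omega m_n(f_n^{-1}(h_ng^{-1}))>0$. This contradicts Definition~\ref{def:expander}(2). Thus (1) holds, and in particular $V$ is infinite.

Write $z(x)=\lim_\omega f_n(x_n)^{-1}g_nV$. For each $k$ there is a finite $D_k\subset G$ such that $z$ takes its value in $D_k^{-1}V/V$ with probability greater than $1-1/k$. Then
\[
m_n\{x\colon f_n(x)\in g_nVD_k\}>1-1/k
\]
for $\omega$-almost all $n$. Choose $n_1<n_2<\cdots$ so that this holds for $n=n_j$ whenever $k\leq j$. Enlarging $D_k$ takes care of the finitely many $j<k$, and we get (2).
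\end{proof}

\begin{remark}\label{rem:sharp}
There are non-exact groups with the Haagerup property \cite{Os}. There are also extensions of groups with the Haagerup property, with locally finite kernel, that do not coarsely embed into Hilbert space \cite{AT}. None of these groups has an infinite subgroup with property (T). So the theorem depends on the spectral gap itself, and not only on its usual consequences.
\end{remark}

\subsection{Groups without expanders}

\begin{corollary}\label{cor:limit}
Let $G$ be a direct limit of countable groups $G_k$, $k\in\N$, with arbitrary connecting homomorphisms. If $G$ contains an expander, then $G_k$ has an infinite subgroup with property \textup{(T)} for all large $k$.
\end{corollary}

\begin{proof}
Every discrete group with property (T) is a quotient of a finitely presented one \cite[Theorem~6.7]{Sh}. Let $\widetilde V\to V$ be such a quotient map, with $V$ as in Theorem~\ref{thm:main}. The homomorphism $\widetilde V\to G$ factors through $G_k$ for large $k$. Its image there has property (T) and maps onto $V$.
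\end{proof}

For example, take any labelling of an expander by a finite alphabet such that the graphs weakly embed in the group it presents, as in \cite{Os}. Then finitely many of the graphs already present a group with an infinite Kazhdan subgroup.

\begin{corollary}\label{cor:list}
No countable group of the following kinds contains an expander:
\begin{enumerate}[(1)]
\item direct limits of sequences of groups with the Haagerup property;
\item locally indicable groups, in particular bi-orderable groups and residually torsion-free nilpotent groups;
\item groups of orientation preserving $C^{1+\alpha}$ diffeomorphisms of the circle, with $\alpha>1/2$;
\item groups of interval exchange transformations;
\item groups of birational transformations of the complex projective plane.
\end{enumerate}
\end{corollary}

\begin{proof}
Case (1) follows from Corollary~\ref{cor:limit}, since a group with both property (T) and the Haagerup property is finite. In cases (2)--(4) every subgroup with property (T) is finite. For (2) this is because such a subgroup is finitely generated and has finite abelianization; for (3) it is the theorem of Navas \cite{Na}; and for (4) it is proved in \cite{DFG}. In case (5), an infinite subgroup with property (T) is conjugate into $\mathrm{PGL}_3(\C)$ by \cite[Theorem~A]{Ca}. It then coarsely embeds into Hilbert space by (F4), and we apply Theorem~\ref{thm:main}(1).
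\end{proof}

\section{Cross-sectional \texorpdfstring{$C^*$}{C*}-algebras of Fell bundles}

\subsection{Projections in reduced cross-sectional algebras}

The construction in \ref{ex:bundle} makes sense for any partial action $\sigma=(\{Y_t\},\{\sigma_t\})$ of $G$ on a locally compact Hausdorff space $Y$. Let $\Bcal$ be its Fell bundle, with fibers $C_0(Y_t)\delta_t$. Take $s_1,\ldots,s_d\in G$ and compact open sets $U_i\subset Y_{s_i^{-1}}$. Put
\[
u_i:=1_{\sigma_{s_i}(U_i)}\delta_{s_i},\qquad
\Delta:=\sum_{i=1}^d(u_i-u_i^*u_i)(u_i-u_i^*u_i)^* .
\]
Let $U$ be the union of the sets $U_i$ and $\sigma_{s_i}(U_i)$, so that $\Delta\in1_UC^*_r(\Bcal)1_U$. If $0$ is isolated in the spectrum of $\Delta$ in this corner, we call the corresponding spectral projection a \emph{Laplacian projection}.

\begin{corollary}\label{cor:laplacian}
Suppose that $G$ has no infinite subgroup with property \textup{(T)}. Then every Laplacian projection $p\in C^*_r(\Bcal)$ belongs to $C_c(\Bcal)$. Consequently, if the Fourier coefficients of $p$ lie in an ideal $\mathcal J$ of $\Bcal$, then $p\in C^*_r(\mathcal J)$.
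\end{corollary}

\begin{proof}
For $y\in U$, the regular representation at $y$ makes the corner act on $\ell^2(G_y)$, where $G_y:=\{t\in G\colon y\in Y_{t^{-1}},\ \sigma_t(y)\in U\}$. There $\Delta$ is the Laplacian of the graph with an edge from $t$ to $s_it$ whenever $\sigma_t(y)\in U_i$. So $p$ is the projection onto the span of the indicator functions of the finite components.

On each finite component, $1-\Delta/2d$ is the Markov operator of a weighted graph with uniform $m$. Its spectral gap is bounded below independently of $y$ and of the component. If these components had unbounded size, the maps $t\mapsto t^{-1}$ would give an expander in $G$, contrary to Theorem~\ref{thm:main}. So their size is at most some $N$. Then $\la p\delta_e,\delta_t\ra=0$ in all these representations, unless $t$ is a product of at most $N$ of the elements $s_i^{\pm1}$. These matrix entries are the values of the $t$-th Fourier coefficient of $p$. Hence only finitely many Fourier coefficients are non-zero, and $p$ is their sum.
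\end{proof}

\subsection{The need for exotic crossed product functors}

Let $V$ be a subgroup of $G$, and $\Acal$ the Fell bundle over $G$ with fiber $\C$ over the elements of $V$ and $0$ elsewhere. It is the bundle of a partial action on $\C$ whose enveloping action is the translation action $\beta$ on $c_0(G/V)$. So $\Acal$ is equivalent to the bundle $\Bcal_\beta$ of $\beta$ \cite[Example~2.3]{AF}. By \cite[Theorem~4.5 and Proposition~4.15]{AF}, $C^*(\Acal)=C^*(V)$ is Morita--Rieffel equivalent to $C^*(\Bcal_\beta)$, and the kernels of the regular representations correspond to each other.

\begin{corollary}\label{cor:full}
Suppose that $G$ contains an expander, and let $V$ be as in Theorem~\ref{thm:main}.
\begin{enumerate}[(1)]
\item The kernel of $C^*(G)\to C^*_r(G)$ contains a non-zero projection.
\item The kernel of $K_0(C^*(\Bcal_\beta))\to K_0(C^*_r(\Bcal_\beta))$ contains an element of infinite order.
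\item If $G$ is torsion-free, the full assembly map
\[
K_0^{\mathrm{top}}(G;c_0(G/V))\to K_0(C^*(\Bcal_\beta))
\]
is not surjective.
\end{enumerate}
\end{corollary}

\begin{proof}
Since $V$ has property (T), there is a projection $p\in C^*(V)\subset C^*(G)$ whose image in every representation is the projection onto the $V$-invariant vectors \cite{AW}. As $V$ is infinite, $p$ vanishes in the regular representation. This gives (1). The trivial representation of $V$ sends $[p]$ to $1\in\Z$, so (2) follows from the equivalence above.

For (3), induction identifies the given map with the full assembly map $K_0^{\mathrm{top}}(V)\to K_0(C^*(V))$ (see \cite[Section~2]{CE}). When $V$ is torsion-free, Atiyah's $L^2$-index theorem \cite{At} says that the canonical trace and the trivial representation agree on the image of this map. On $[p]$ they take the values $0$ and $1$.
\end{proof}

Let $G$ be a finitely generated torsion-free group into which an expander of bounded degree weakly embeds. By \cite[Section~7]{HLS} the reduced assembly map fails to be bijective for some commutative coefficient algebra, and by Corollary~\ref{cor:full} so does the full one. Therefore a crossed product functor that makes the assembly map of $G$ bijective for all coefficients must be exotic. Whether such a functor always exists, as conjectured in \cite{BGW}, is not decided by our results.

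\end{document}
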